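# 2-Calabi–Yau categories, Cohomological Hall Algebras, and Cramer's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a cohomological analogue of Cramer's theorem for smooth and proper 2-Calabi–Yau categories, including those of K3 and abelian surfaces. To a component of the stability manifold we attach a single Lie superalgebra. Each stability condition determines a triangular decomposition of it, and the cohomological Hall algebra of the heart is the completed enveloping algebra of the positive half. As consequences, we obtain a sheaf of Hall algebras on the stability manifold and extend Markman's generation theorem to all Mukai vectors. The main tool is a trace for singular stacks with good moduli spaces.

---

*Cramer's theorem* [Cr] states that the Hall algebras of two derived equivalent hereditary categories over a finite field are halves of the same double. Sala, Schiffmann and Shimpi [SSS] raise two problems for the *cohomological Hall algebras* (COHAs) of two-dimensional categories: to find the analogue of this theorem, and to organise the COHAs into a sheaf on the stability manifold. Their evidence comes from Kleinian singularities. There the hearts are limits of braid translates of one module category, and the double, an affine Yangian, is known in advance. Neither feature is available on a K3 surface.

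We construct the double in the smooth and proper setting. Let $\mathscr C$ be an indecomposable admissible subcategory of the derived category of a smooth complex projective variety, equipped with a 2-Calabi–Yau structure. Let $\Lambda$ be its numerical Grothendieck group. Let $\mathrm{Stab}^\circ$ be a connected component of the space of numerical stability conditions with the support property, on which semistability is open and bounded in the sense of [BL+]. Examples are the distinguished components for K3 and abelian surfaces, possibly twisted, and for the Kuznetsov components of cubic and Gushel–Mukai fourfolds [To, BL+, PPZ].

**Theorem A (= 5.1).** *There is a $\Lambda$-graded Lie superalgebra $\hat{\mathfrak g}=\hat{\mathfrak h}\oplus\bigoplus_{v\neq0}\hat{\mathfrak g}_v$, where $\hat{\mathfrak h}$ is an abelian algebra of tautological classes, with the following properties.*

1. *For every $\sigma=(Z,\mathcal P)\in\mathrm{Stab}^\circ$, the COHA $\mathbf{HA}_\sigma$ of the heart $\mathcal P(0,1]$ exists. It is the Harder–Narasimhan completion of $\mathsf U(\hat{\mathfrak n}_\sigma)$, where $\hat{\mathfrak n}_\sigma$ is the sum of the $\hat{\mathfrak g}_v$ for which $Z(v)$ has phase in $(0,1]$.*
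2. *For every $\sigma$ we have $\hat{\mathfrak g}=\hat{\mathfrak n}_{\sigma[1]}\oplus\hat{\mathfrak h}\oplus\hat{\mathfrak n}_\sigma$.*
3. *A Fourier–Mukai equivalence $\mathscr C\to\mathscr C'$ matching the chosen components induces an isomorphism of their Lie superalgebras.*

For twisted K3 surfaces, autoequivalences permute the components transitively [CC]. In that case every stability condition is covered, and the isomorphism class of $\hat{\mathfrak g}$ depends only on the derived category.

The closest earlier work is that of Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DH+]. They construct a cocommutative coproduct, and show that the COHA of coherent sheaves on a symplectic surface is a completed enveloping algebra. We use their coproduct, and the results of [Da, DHS] on a single phase, to obtain one Lie algebra for each heart. The new point is that all these Lie algebras are halves of one. For Hall Lie algebras of root categories, a statement in this spirit is due to Peng and Xiao [PX].

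The word "double" refers here to the triangular decomposition; we do not construct a Hopf pairing. We do not treat torus-equivariant deformations. The Kleinian categories of [SSS] are not smooth, so their results are not a special case of ours.

### A sheaf on the stability manifold

**Theorem B (= 5.2).** *The constant sheaf $\mathsf U(\hat{\mathfrak g})$ on $\mathrm{Stab}^\circ$ has a subsheaf of algebras $\mathcal U$ whose stalk at $\sigma$ completes to $\mathbf{HA}_\sigma$ whenever $\mathcal P(1)=0$. In general, $\mathbf{HA}_\sigma$ is the completed smash product of $\mathcal U_\sigma$ with the COHA of $\mathcal P(1)$. No larger subsheaf has all its stalks inside the COHAs.*

### Tautological generation

Each $\hat{\mathfrak g}_v$ is the affinised BPS cohomology of the moduli space $M_v$. It equals $H^*(M_v)[u]$ when all semistable objects of class $v$ are stable.

**Theorem C (= 5.3).** *For every $v\neq0$, the space $\hat{\mathfrak g}_v$ is generated by one element under tautological classes.*

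For smooth moduli of sheaves this is Markman's theorem [Ma]. It was extended to one-dimensional Mukai vectors in [DH+], and the analogue for preprojective algebras is proved in [DH].

### Integrals and vertex operators

We realise $\hat{\mathfrak g}$ by non-negative modes in Joyce's vertex algebra [GJT], which depends on no heart. For quivers, COHAs and this vertex algebra are compared in [JKL].

A primitive class of a COHA gives a vertex operator once it can be integrated over a singular Artin stack. We show that primitive classes are torsion for the action of tautological classes, and that torsion classes have canonical integrals. These integrals are unchanged by wall-crossing. The Hall bracket then becomes the Borcherds bracket by varying the stability of triples, in the sense of Bradlow and García-Prada [BG]. Brackets between opposite phases are computed with Hecke correspondences modelled on Nakajima's [Na].

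### Outline

Section 1 constructs the COHAs and describes their primitive classes. Section 2 constructs the integral. Section 3 compares the two brackets, and §4 treats opposite phases. The main theorems are deduced in §5.

### Notation

Coefficients are complex. Commutators are supercommutators, and Koszul signs are suppressed. We write $\omega$ for the dualising complex and $q^!$ for Gysin pullback along a quasi-smooth map [Kh]. Weights on stacks are those of [Tu].

The pairing $(v,w)=-\chi(v,w)$ on $\Lambda$ is even and non-degenerate. Fix a bimultiplicative sign $\varepsilon$ with $\varepsilon(v,w)\varepsilon(w,v)=(-1)^{(v,w)}$. We abbreviate Harder–Narasimhan to HN. The *mass* of an object is $\sum|Z(E_i)|$, summed over its HN factors.

## 1. Hall algebras of stability conditions

### 1.1. Torsion classes

Let $\mathfrak M=\bigsqcup_v\mathfrak M_v$ be the Toën–Vaquié stack of objects of $\mathscr C$. Let $\mathcal Ext(B,A)$ be the complex $\mathrm{RHom}(B,A)$ on $\mathfrak M\times\mathfrak M$. For $g\in H^*(\mathfrak M)$ and a family of objects $E$, write $g(E)$ for the pullback of $g$.

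For a family of triangles $A\to E\to B$, scaling the connecting map shows that $g(E)=g(A\oplus B)$. Hence $[1]$ acts on $H_*(\mathfrak M)$ as the antipode, and $[2]$ acts trivially.

Let $\hat{\mathfrak h}\subset H^*(\mathfrak M)$ be spanned by the slant products of the classes $\mathrm{ch}_k\mathcal Ext$ with homology classes of one factor. Its elements are additive under $\oplus$.

Scalar automorphisms give a derivation $\partial$ of $H^*(\mathfrak M_v)$ of degree $-2$. Put $R_v=\ker\partial$. For $v\ne0$, choose an object $W$ with $\chi(W,v)>0$ and set
$$u=\frac{c_1\mathcal Ext(W,-)}{\chi(W,v)},\qquad \sum_j\xi_j=e^{-u}\,\mathrm{ch}\,\mathcal Ext(W,-),\qquad \xi_j\in R_v^{2j}.$$
Then $\partial u=1$ and $H^*(\mathfrak M_v)=R_v[u]$.

Whenever finitely many classes in an open half-space are involved, we take $\chi(W,-)$ positive on all of them. On a family $A\oplus B$, put $z=u(A)-u(B)$. For $g\in\ker\partial$, the class $g(A\oplus B)$ is a polynomial in $z$ whose coefficients are killed by both derivations. The polynomial $\xi_2(A\oplus B)$ is quadratic, with a non-zero scalar as leading coefficient.

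Let $\mathfrak U\subset\mathfrak M_v$ be an open substack of finite type consisting of objects of a heart. A bar denotes rigidification by scalars, so $H^{BM}(\mathfrak U)=H^{BM}(\overline{\mathfrak U})[u]$.

**Definition 1.1.** The space $\mathfrak g(\mathfrak U)\subset H^{BM}(\overline{\mathfrak U})$ of *torsion classes* consists of the classes killed by $R_v^{\geq N}$ for some $N$. We put $\hat{\mathfrak g}(\mathfrak U)=\mathfrak g(\mathfrak U)[u]$.

### 1.2. The Hall product

Write $\mathfrak M_v(I)$ for the open substack of objects of $\mathcal P(I)$. It has finite type when the interval $I$ has length less than $1$. Put $\mathfrak M_v^\sigma=\mathfrak M_v((0,1])$. Write $\mathfrak M_v^{ss}$ for the semistable stack, and put $\mathfrak g^\sigma_v=\mathfrak g(\mathfrak M_v^{ss})$.

The derived stack $\mathfrak E$ of exact sequences $0\to A\to E\to B\to0$ in the heart, with $A,B$ of classes $v,w$, gives a diagram
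$$\mathfrak M^\sigma_v\times\mathfrak M^\sigma_w\xleftarrow{\ q\ }\mathfrak E\xrightarrow{\ p\ }\mathfrak M^\sigma_{v+w}.$$

**Lemma 1.2.**

1. *Given $m$, there are non-empty open sets of stability conditions $\sigma'$, arbitrarily near $\sigma$, whose hearts contain the same objects of $\sigma$-mass at most $m$ as the heart of $\sigma$.*
2. *The map $q$ is quasi-smooth, and $p$ is representable and proper. Over a quasi-compact open part of $\mathfrak M^\sigma_{v+w}$, the diagram is unchanged on replacing $\sigma$ by such a $\sigma'$, for $m$ large.*
3. *Mass is upper semicontinuous on $\mathfrak M_v^\sigma$.*

*Proof.* (1) By the support property, for small $\eta$ no semistable object of mass at most $m$ has phase in $(0,2\eta]$. Take $\sigma'$ within distance less than $\eta$ of the rotation of $\sigma$ with heart $\mathcal P(\eta,1+\eta]$.

(2) The relative tangent complex $\mathcal Ext(B,A)[1]$ of $q$ has amplitude $[-1,1]$. If $E$ ranges over a bounded family, its HN phases are bounded away from $0$, and so are those of $B$. This bounds the mass of $B$. The triangle inequality for mass [Ik] then bounds that of $A$. The bounds are uniform near $\sigma$. Thus $p$ has finite type, and (1) gives the last assertion.

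We may now assume $Z$ rational. The heart is then noetherian [AP]. Saturating a subobject of the generic fibre verifies the valuative criterion, as in [BL+, §11].

(3) Fix classes $v_1,\dots,v_k$ of strictly decreasing phases. By (2), the objects having a filtration with these successive classes form a closed set. Their HN polygons contain the polygon of the filtration. So their mass is at least $\sum|Z(v_i)|$, with equality exactly when the filtration is the HN filtration. Only finitely many HN types meet a given $\mathfrak M_v(I)$ with $|I|<1$. ∎

The construction of [PS] therefore makes
$$\mathbf{HA}_\sigma=\bigoplus_v\varprojlim_{\eta\to0}H^{BM}\big(\mathfrak M_v((\eta,1])\big),\qquad a*b=\varepsilon(v,w)\,p_*q^!(a\boxtimes b)$$
an associative topological algebra. Write $\mathbf{HA}_\phi$ for the COHA of $\mathcal P(\phi)$.

### 1.3. Primitive classes

We use two known results.

**Theorem 1.3** ([AHH, BL+, Da, DHS]). *Fix a phase $\phi$.*

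1. *There are proper good moduli spaces $\pi\colon\mathfrak M^{ss}_v\to M_v$. Étale locally at a polystable object, $\pi$ is the corresponding map for the preprojective algebra of its Ext-quiver.*
2. *The complex $\mathcal H_v=\pi_*\omega[-(v,v)]$ is pure and lies in perverse degrees $\geq0$.*
3. *There are Hodge submodules $\mathcal{BPS}_v\subset{}^pH^0\mathcal H_v$ such that $\mathbf{HA}_\phi\cong\mathrm{Sym}\big(\bigoplus_vH^*(\mathcal{BPS}_v)[u]\big)$ as graded vector spaces.*
4. *If the classes of $\mathcal P(\phi)$ lie on a ray of positive square, then $\bigoplus\mathcal{BPS}_v$ is generated under commutators by the intersection complexes of the stable loci. If $\mathcal P(\phi)$ consists of the finite length twisted sheaves on a surface $S$, then $H^*(\mathcal{BPS}_v)\cong H^*(S)$ for every positive length.*

**Theorem 1.4** ([DH+]). *The algebra $\mathbf{HA}_\sigma$ is a cocommutative topological bialgebra. Its coproduct $\Delta$ comes from a morphism $\omega\to\oplus_*\omega$ of shifted dualising complexes, equivariant for scalars. In particular $\Delta$ commutes with open restriction, cap products and $\partial$.*

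The applications in [DH+] concern coherent sheaves. We recall the construction, which is the same for any open abelian subcategory with $p$ proper. Dimensional reduction identifies the COHA with the vanishing cycle COHA of pairs $(E,\theta\in\mathrm{End}\,E)$. Requiring the spectrum of $\theta$ to lie in an open set $D\subset\mathbb C$ is a Serre condition, so restriction to this locus is an algebra homomorphism. For a disc it is an isomorphism, by translation and scaling. For two disjoint discs the category splits as a product, and restriction is $\Delta$.

The next statement is the counterpart, for Bridgeland hearts, of results proved for sheaves in [DH+]. We add the description by torsion.

**Proposition 1.5.** *Let $I\subset(0,1]$ be an interval of length less than $1$ containing the phase of $v$.*

1. *The space $H^{BM}(\mathfrak M_v(I))$ is pure. A class in it is primitive if and only if it lies in $\hat{\mathfrak g}(\mathfrak M_v(I))$, if and only if a power of $\xi_2$ kills it.*
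2. *Restriction $\mathfrak g(\mathfrak M_v(I))\to\mathfrak g_v^\sigma$ is bijective, and $\dim\mathfrak g_v^\sigma=\dim H^*(\mathcal{BPS}_v)$.*
3. *The space $\mathfrak p_\sigma=\bigoplus\hat{\mathfrak g}_v^\sigma$, summed over phases in $(0,1]$, is a Lie subalgebra of $\mathbf{HA}_\sigma$. Moreover $\mathbf{HA}_\sigma$ is the HN completion of $\mathsf U(\mathfrak p_\sigma)$: in each degree, the PBW direct sum over HN types is replaced by a product.*
4. *If the classes of $\mathcal P(\phi)$ lie on a ray of positive square, then $\mathfrak g_v^\sigma=H^*(\mathcal{BPS}_v)$.*

*Proof.* An HN stratum is an iterated vector bundle stack over a product of semistable stacks, since Serre duality kills the relevant $\mathrm{Ext}^2$. Its homology is pure by Theorem 1.3. Hence the long exact sequences of the stratification split, and $C=\bigoplus_vH^{BM}(\mathfrak M_v(I))$ is pure. Filtering by mass gives
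$$\mathrm{gr}\,C=\bigotimes_{\phi\in I}\mathbf{HA}_\phi .$$
Here $x_1\otimes\dots\otimes x_k$, with decreasing phases, is represented by the Hall product of any lifts.

Mass is additive, so $\Delta$ respects the filtration. Expand $\Delta(x_1*\dots*x_k)$ by multiplicativity. Each term is supported on pairs $(E',E'')$ with filtrations whose direct sum has the classes of the $x_i$. In the lowest possible mass this sum is the HN filtration, so only the semistable parts of the $\Delta(x_i)$ contribute. The displayed identity is therefore one of coalgebras.

By Milnor–Moore, the graded dual of $\mathrm{gr}\,C$ is the free supercommutative algebra on the duals of the semistable primitive spaces. These generators lie in the lowest filtration step of their degree. The dual of $C$ is thus free on the same generators. So restriction to the semistable locus is bijective on primitive classes.

The primitive classes are stable under $H^*(\mathfrak M_v)$ and $\partial$. They therefore form a space $P[u]$, with $P$ an $R_v$-submodule of $\ker\partial$. Comparing Milnor–Moore with Theorem 1.3(3) gives $\dim P=\dim H^*(\mathcal{BPS}_v)<\infty$. So $P$ is torsion. Conversely, $\xi_2(A\oplus B)$ acts injectively on the homology of a product, because its leading coefficient in $z$ is a non-zero scalar. A class killed by a power of $\xi_2$ is therefore primitive. This proves (1) and (2).

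Commutators of primitive classes are primitive. The rest of (3) follows from the description of $\mathrm{gr}\,C$ and the PBW theorem.

For (4), the reduced coproduct maps $\mathcal H_v$ to a complex in perverse degrees $\geq0$ supported off the stable locus. It kills the intersection complex. Thus $H^*(\mathcal{BPS}_v)\subset P$ by Theorem 1.3(4), and the dimensions agree. ∎

## 2. Traces for good moduli spaces

### 2.1. Renormalised homology

Stacks in this section are classical, of finite type, with affine diagonal. We use the renormalised pushforward $f_\blacktriangle$ of D-modules [DG, §§9–10]. It is compatible with composition, base change and products, and it maps to $f_*$. The two agree when the relative stabilisers have unipotent identity components.

Let $H^\blacktriangle(\mathfrak X)$ be the renormalised cohomology of $\omega_{\mathfrak X}$. It is an $H^*(\mathfrak X)$-module mapping to $H^{BM}(\mathfrak X)$. It has representable proper pushforwards, and Gysin pullbacks along quasi-smooth maps with unipotent relative stabilisers.

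Call $\mathfrak X$ *good* if it has a separated good moduli space $\pi\colon\mathfrak X\to X$. Let $p\colon\mathfrak Y\to\mathfrak X$ be representable and proper. A rational line bundle $\ell$ on $\mathfrak Y$ is *$p$-positive* if, in each geometric fibre $p^{-1}(x)$, it has positive degree on the closure of every one-dimensional orbit of a subgroup $\mathbb G_m\subset\mathrm{Aut}(x)$. This holds if $\ell$ is relatively ample, or if $p$ is the identity. Write $\mathfrak Y^\ell$ for the Hilbert–Mumford semistable locus.

**Theorem 2.1.** *Every good stack has a trace $\pi_\blacktriangle\omega_{\mathfrak X}\to\omega_X$. It is compatible with products and is the usual trace when stabilisers are finite. For $X$ proper it gives a map $\int_{\mathfrak X}\colon H^\blacktriangle(\mathfrak X)\to\mathbb C$.*

*If $\ell$ is $p$-positive, then $\mathfrak Y^\ell$ is open and good, and its moduli space is proper over $X$. For $X$ proper and $c\in H^\blacktriangle(\mathfrak Y)$,*
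$$\int_{\mathfrak X}p_*c=\int_{\mathfrak Y^\ell}c .\tag{2.1}$$

For smooth properly stable stacks, a pushforward on Chow groups was constructed in [ES]. Our method instead resembles Totaro's approximation of classifying spaces.

### 2.2. Construction

Write $X^{\rm fin}\subset X$ for the open set over which stabilisers are finite.

**Lemma 2.2.** *Let $\mathfrak X=[P/G]$ be good, with $G$ reductive. Suppose the fixed loci in $P$ of non-trivial cocharacters have dimension at most $d$. There is a constant $c_G$ with the following property. If the pullback of $\mathcal F$ to $P$ lies in perverse degrees $\leq-d-c_G$, then the mapping space $\mathrm{Map}(\pi_\blacktriangle\mathcal F,\omega_X)$ is unchanged by restriction to $X^{\rm fin}$.*

*Proof.* Closed points have reductive stabilisers. So $X'=X\smallsetminus X^{\rm fin}$ is covered by images of these fixed loci, and $\omega_{X'}$ lies in perverse degrees $\geq-d$. The map $\mathfrak X\to X\times\mathrm BG$ is affine. By Artin vanishing, $\pi_\blacktriangle$ is right t-exact up to a shift depending only on $G$. For suitable $c_G$ we get $\mathrm{Ext}^k(\pi_\blacktriangle\mathcal F,\omega_{X'})=0$ for $k\le1$. The localisation triangle gives the claim. ∎

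*Proof of Theorem 2.1.* By [AHR] there is an étale cover $U\to X$ over which $\mathfrak X$ is a quotient by a general linear group $G$. Let $\mathcal V$ be the vector bundle of the standard representation, and let $U_\bullet$ be the Čech nerve. For $\Sigma\subset\{0,\dots,n\}$, let $\mathfrak X_{n,\Sigma}$ be the total space of $\bigoplus_{i\in\Sigma}\mathrm{pr}_i^*\mathcal V^{\oplus N}$ over $\mathfrak X\times_XU_n$. This is a good stack. Let $\mathsf T_{n,\Sigma}$ be its space of maps $\pi_\blacktriangle\omega\to\omega$.

Suppose $\Sigma\neq\emptyset$, and let $\rho$ be the rank of the bundle. The dualising complex lies in perverse degrees at most $\mathrm{const}-\rho$. The fixed loci have dimension at most $\mathrm{const}+\rho-N$. The constants do not depend on $n$, $\Sigma$ or $N$. For $N$ large, Lemma 2.2 identifies $\mathsf T_{n,\Sigma}$ with the discrete set of locally constant functions on the finite-stabiliser locus. The usual trace is a distinguished point of this set.

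An inclusion $\Sigma\subset\Sigma'$ gives closed embeddings of stacks and of moduli spaces. By adjunction it gives a map $\mathsf T_{n,\Sigma'}\to\mathsf T_{n,\Sigma}$. These maps, and the étale face maps, preserve distinguished points. We thus obtain maps from the nerve of the poset of non-empty subsets of $\{0,\dots,n\}$ to $\mathsf T_{n,\emptyset}$, compatibly with faces. This nerve is contractible. Étale descent now yields the trace on $X$.

Taking the disjoint union of two covers shows that the trace is independent of the cover and of the large faithful bundle used. Using external sums of bundles gives compatibility with products. The assertion on finite stabilisers is clear.

Next consider $p$ and $\ell$. Work étale locally on $X$, with a norm on cocharacters pulled back from $\mathrm BG$. We use the intrinsic GIT theorem of [HL], also stated in [GHZ]. For a strictly $\Theta$-monotone and S-monotone numerical invariant on a finite type stack, the semistable locus is open and has a separated good moduli space. This space is proper over the base if the stack satisfies the existence part of the valuative criterion. That last condition holds because $\mathfrak Y\to X$ is universally closed.

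To check monotonicity, take a map to $\mathfrak Y$ from one of the punctured test stacks $\Theta_R\smallsetminus0$ or $\overline{ST}_R\smallsetminus0$. Its composite with $p$ extends, since $\mathfrak X$ is good [AHH]. The closure of the resulting rational section of $p$ is a proper equivariant modification on which the map extends. Along its exceptional orbit curves the norm is constant. The weight of $\ell$ is strictly monotone by $p$-positivity. This is the required condition.

Finally, pull $\mathfrak Y$ back to each $\mathfrak X_{n,\Sigma}$. For $N$ large, Lemma 2.2 also applies to the stacks $(\mathfrak Y_{n,\Sigma})^\ell$. These stacks and the total spaces over $\mathfrak Y^\ell$ have common saturated neighbourhoods of the zero section, because good moduli maps separate disjoint closed substacks. So they compute the trace of $\mathfrak Y^\ell$.

Both sides of (2.1) now come from compatible families of maps $\pi_\blacktriangle p_*\omega\to\omega$ over the $\mathfrak X_{n,\Sigma}$. Over the finite-stabiliser locus every point is semistable, and both maps are the usual proper pushforward. By Lemma 2.2 they are the same point of a discrete space whenever $\Sigma\ne\emptyset$. They therefore glue to the same map. ∎

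### 2.3. Torsion classes and projective bundles

**Lemma 2.3.** *For $|I|<1$, every class in $\mathfrak g(\mathfrak M_v(I))$ lifts to $H^\blacktriangle(\overline{\mathfrak M}_v(I))$.*

*Proof.* Put $n=\chi(W,v)$, and choose $N$ such that $\xi_2^N,\dots,\xi_n^N$ kill the class. Let $\mathcal K\to\omega$ be the iterated fibre of these operators on $\omega$.

By purity and induction on the number of fibres, $H^i(\mathcal K)$ has weights $\leq i$, and its weight $i$ part is the common kernel of the operators in $H^i(\omega)$. So the class lifts to $H^*(\mathcal K)$.

Let $E=\bigoplus E_i$ with each $E_i$ indecomposable. On the Lie algebra of a maximal torus of $\mathrm{Aut}(E)/\mathbb G_m$, the $\xi_j$ are multiples of the power sums of $n$ weights with sum zero. The weight of $E_i$ occurs $\chi(W,E_i)>0$ times. These power sums have no common zero except the origin. Hence $\mathcal K$ has finite-dimensional cohomology on each residual gerbe. It is therefore *safe* in the sense of [DG, §§9.2, 10], and its ordinary and renormalised cohomologies agree. ∎

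For a perfect complex $\mathcal G$ of rank $r$ and scalar weight $\pm1$, put
$$e(\mathcal G)=\sum_{i\geq0}(\pm u)^{r-i}\,c_i(\mathcal G)|_{u=0}.$$
Let $\mathrm{Res}_u$ take the coefficient of $u^{-1}$. Suppose $\mathcal G$ has amplitude $[0,1]$. The complement of the zero section in its total space is then a derived projective bundle $\mathbb P(\mathcal G)$ over the rigidified base.

**Lemma 2.4.** *Gysin pullback to $\mathbb P(\mathcal G)$, followed by cap product with a polynomial $g(u)$ and pushforward, is cap product with $\pm\mathrm{Res}_u\,g/e(\mathcal G)$. The sign is the weight. This holds in both $H^{BM}$ and $H^\blacktriangle$.*

*Proof.* The operation is an endomorphism of $\omega$, hence a cohomology class, and it commutes with base change. After pulling back to the gerbe, it suffices to compute on the smooth stack of perfect complexes of amplitude $[0,1]$.

Stratify that stack by the ranks $(a,b)$ of $H^0$ and $H^1$. The strata have the cohomology of $\mathrm B(\mathrm{GL}_a\times\mathrm{GL}_b)$. The Euler classes of their normal bundles $\mathrm{Hom}(H^0,H^1)$ are not zero divisors. So a class is determined by its restrictions to these classifying stacks. There the complex splits, and the claim is the usual projective bundle formula. ∎

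## 3. From Hall algebras to vertex operators

### 3.1. Joyce's vertex algebra

By Serre duality, $\mathcal Ext$ has the symmetry required in Joyce's construction [GJT]. So $V=H_*(\mathfrak M)$ is a vertex superalgebra. For $x\in V_v$ and $y\in V_w$, its fields $Y(x,z)=\sum x_{(k)}z^{-k-1}$ are given by
$$\langle Y(x,z)y,g\rangle=\varepsilon(v,w)\Big\langle x\boxtimes y,\ \big(e^{z\partial_A}g(A\oplus B)\big)\sum_iz^{\chi(v,w)-i}c_i\mathcal Ext(B,A)\Big\rangle .$$
The translation operator $D$ is dual to $\partial$. For $k,l\geq0$ the Borcherds identity gives
$$(x_{(k)}y)_{(l)}=\sum_j(-1)^j\binom kj[x_{(k-j)},y_{(l+j)}].\tag{3.1}$$
Let $\mathfrak L_v$ be the span of the modes $x_{(k)}$ with $x\in V_v$ and $k\geq0$. Then $[\mathfrak L_v,\mathfrak L_w]\subset\mathfrak L_{v+w}$. We let $\hat{\mathfrak h}$ act on $V$ by cap product.

For $v\neq0$, put $\bar V_v=\{x\in V_v: x\cap u=0\}\cong V_v/DV_v$. Its dual is $R_v$. Every element of $\mathfrak L_v$ can be written $\sum_{k\leq m}(x_k)_{(k)}$ with $x_k\in\bar V_v$. We say it has *order* at most $m$.

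**Lemma 3.1.** *If such a sum kills the point class $[F]$ of an object with $(F,v)>m$, then every $x_k$ vanishes.*

*Proof.* Put $r=(F,v)$. Adding $F$ is a homotopy equivalence. So for every $g\in R_v[u]$,
$$\mathrm{Res}_u\sum_ku^k\big\langle x_k,\ g\,e(\mathcal Ext(F,-))\big\rangle=0,$$
where $x_k$ is applied to the coefficients. The Euler class is $u^{-r}$ plus terms with coefficients of positive degree. Take $g=g_0u^{r-1-k}$, with $g_0\in R_v$ of the largest degree occurring in any $x_j$. It follows that all components of that degree vanish. ∎

### 3.2. Framings

Call $\sigma$ *generic* if non-proportional classes have $\mathbb R$-linearly independent charges. Such $\sigma$ are dense. For them, the classes of a non-zero $\mathcal P(\phi)$ lie on one ray, which we order in the obvious way.

A *framing* of $v$ is an object $F$ with $(F,v)>0$ such that $\mathrm{Ext}^i(F,A)=0$ for $i\neq1$ and all $A\in\mathcal P(\phi)$ of class at most $v$. There are three cases, according to the sign of the square of the ray.

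* **Spherical case.** Stable objects have square $-2$. There is only one, since $\chi>0$, and it has no self-extensions.
* **Isotropic case.** A component $S$ of the moduli space for the smallest class $\delta$ is a smooth proper symplectic surface. Distinct stable objects of $\mathcal P(\phi)$ are orthogonal. By the Bondal–Orlov criterion [Ca], the twisted universal object embeds $\mathsf D^b(S,\alpha)$ in $\mathscr C$. This is an equivalence, since $\mathscr C$ is Calabi–Yau and indecomposable. Hence $\mathcal P(\phi)$ consists of the finite length sheaves. The shift by $[1]$ of a twisted vector bundle is a framing.
* **Hyperbolic case.** The Ext-quiver of a stable object has at least two loops. Its preprojective algebra has simple modules of every dimension arbitrarily near the origin. By Theorem 1.3(1), there are stable objects of arbitrarily large class. Any of them of class greater than $v$ is a framing.

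**Lemma 3.2.** *For any $\sigma$, the integral of a class in $H^\blacktriangle(\overline{\mathfrak M}{}^{ss}_v)$ depends only on its image in $H^{BM}$.*

*Proof.* For $\sigma'$ near $\sigma$, the $\sigma'$-semistable stack is $(\mathfrak M_v^{ss})^\ell$. Here $\ell$ is the determinant line bundle of a rational form vanishing on $v$, with the same signs as $\mathrm{Im}(Z'(-)/Z'(v))$ on the finitely many classes of subobjects in $\mathcal P(\phi)$. By (2.1) we may assume $\sigma$ generic.

There is then a vector bundle $\mathcal G$ of weight one and rank $r>0$ on $\mathfrak M_v^{ss}$. Take $\mathrm{Ext}^1(F,-)$ for a framing $F$, or the multiplicity bundle in the spherical case. We have $\mathrm{Res}_u\,\partial e(\mathcal G)/e(\mathcal G)=r$. By Lemma 2.4 and (2.1), $r\int c$ is the integral of $\partial e(\mathcal G)\cap c$ over the semistable locus of $\mathbb P(\mathcal G)$ for $\det\mathcal G$.

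That locus consists of the vectors in $\mathcal G(A)$ that come from no proper subobject. Such pairs have no automorphisms, so the locus is a proper algebraic space. On it $H^\blacktriangle=H^{BM}$. ∎

By Lemmas 2.3 and 3.2, a class $a\in\mathfrak g_v^\sigma$ determines an element $\bar a\in\bar V_v$ by $\langle\bar a,g\rangle=\int g\cap a$. Define
$$\iota\colon\hat{\mathfrak g}^\sigma_v\to\mathfrak L_v,\qquad\iota(u^ka)=\bar a_{(k)} .$$
Explicitly, for $a\in\hat{\mathfrak g}^\sigma_v$ and $y\in V_w$,
$$\langle\iota(a)y,g\rangle=\varepsilon(v,w)\,\mathrm{Res}_u\int\big\langle y,\ g(A\oplus B)\,e(\mathcal Ext(B,A))\big\rangle\cap a .\tag{3.2}$$
This does not depend on the choice of $u$. For $f\in\hat{\mathfrak h}$ we have $[f,\iota(a)]=\iota(f\cap a)$.

**Proposition 3.3.** *The spaces $\hat{\mathfrak g}^\sigma_v$ and the maps $\iota$ are locally constant in $\sigma$. In particular, the subspace $\hat{\mathfrak g}_v=\iota(\hat{\mathfrak g}^\sigma_v)$ of $\mathfrak L_v$ is independent of $\sigma$.*

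*Proof.* The choice of phase modulo $2$ is immaterial, since $[2]$ acts trivially on $V$. If $Z(v)=0$, there are no semistable objects of class $v$ near $\sigma$. Otherwise rotate so that $v$ has phase $1/2$. For $\sigma'$ near $\sigma$,
$$\mathfrak M_v^{\sigma'\text{-}ss}\subset\mathfrak M_v^{\sigma\text{-}ss}\subset\mathfrak M_v^{\sigma'}((\tfrac13,\tfrac23))\subset\mathfrak M_v^{\sigma}((\tfrac14,\tfrac34)).$$
By Proposition 1.5, both composites of two consecutive inclusions induce bijections on torsion classes. Hence every inclusion does. The first preserves integrals, as in the proof of Lemma 3.2. ∎

Let $\sigma$ be generic. Let $K$ be a family over a proper algebraic space $T$ such that
$$\mathrm{Ext}^i(K_t,A)=0\quad\text{for } i\neq1,2\text{ and all }A\in\mathcal P(\phi)\text{ of class at most }v.\tag{3.3}$$
Define two spaces, each quasi-smooth over $T\times\mathfrak M^{ss}_v$:

* $Q(K,v)$ parametrises maps $K_t\to A[1]$ that remain non-zero in every non-zero quotient of $A$. It carries the family of fibres of these maps.
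* $Q^-(K,v)$ parametrises maps $A\to K_t$ that are non-zero on every non-zero subobject of $A$. It carries the family of cones.

For $x\in H_*(T)$, let $[K,x]\in V$ be its image. Let $a^-\in\hat{\mathfrak g}^\sigma_{-v}$ be the image of $a$ under $[1]$.

**Lemma 3.4.** *Both spaces are proper algebraic spaces. The Gysin pullback of $a\boxtimes x$ to $Q(K,v)$ maps to $\varepsilon(v,K)\,\iota(a)[K,x]$ in $V$. Its pullback to $Q^-(K,v)$ maps to $\pm\iota(a^-)[K,x]$.*

*Proof.* The spaces are the semistable loci of $\mathbb P(\mathcal Ext(K,A)[1])$ and $\mathbb P(\mathcal Ext(A,K))$, for the determinant of $\mathcal Ext(W,A)$ and its inverse. Stabilisers are trivial. Indeed, if $\gamma$ fixes the map, then the image of $\gamma-1$ is zero by (3.3) and the defining condition. Now apply Theorem 2.1 and Lemma 2.4, and compare with (3.2). For $Q^-$, also use Serre duality. ∎

For a framing $F$, the family $A\to K\to F$ over $Q(F,v)$ satisfies (3.3). Indeed, the map $\mathrm{Hom}(A,A')\to\mathrm{Ext}^1(F,A')$ is injective, because $\mathrm{Ext}^1(F,-)$ is exact.

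### 3.3. Comparison of brackets

**Theorem 3.5.** *For every $\sigma$, the map $\iota$ is a homomorphism of Lie superalgebras on $\mathfrak p_\sigma$.*

Fix $a\in\hat{\mathfrak g}_v^\sigma$ and $b\in\hat{\mathfrak g}_w^\sigma$. Their bracket is determined by its restriction to the semistable locus. Torsion classes restrict to torsion classes. So by Lemma 1.2 and Proposition 3.3, we may move $\sigma$ within a non-empty open set.

*Proof for proportional classes.* Take $\sigma$ generic. In the spherical case both brackets vanish: there are no torsion classes in degree twice a root, and $e(\mathcal Ext)=z^2$ has no pole.

Otherwise choose a framing $F$ of $v+w$, and let $B\to K\to F$ be the family over $Q(F,w)$. A map $K\to A[1]$ is the same as an extension $E$ of $B$ by $A$, together with a lift of $F\to B[1]$ to $E[1]$. The non-vanishing conditions match. Thus $Q(K,v)$ is the base change of $\mathfrak E$ to $Q(F,v+w)$, with the same relative derived structure over $\mathfrak M_v^{ss}\times\mathfrak M_w^{ss}$.

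By Lemma 3.4, $\iota(a)\iota(b)[F]$ is $\varepsilon(v+w,F)$ times the image of the pullback of $a*b$ to $Q(F,v+w)$. Hence $[\iota a,\iota b]-\iota[a,b]$ kills $[F]$. Replace $F$ by a large multiple and apply Lemma 3.1. ∎

Now suppose $v,w$ are not proportional. We may assume $Z=-d+ir$ with $d,r$ integral, $r(v),r(w)>0$, and $\mu(v)<\mu(w)$, where $\mu=d/r$.

For rational $s>0$ and real $t>0$, give the abelian category of arrows $A\to E$ in the heart the slope
$$\frac{d(E)+s\,d(A)+t\,r(A)}{r(E)+s\,r(A)} .$$
Let $\mu_t$ be the slope of the class $(v,v+w)$, and let $\mathfrak E_t$ be the stack of semistable arrows of that class. Let $\theta_t$ be the numerator minus $\mu_t$ times the denominator. For rational $t$, let $\ell_t$ be the corresponding determinant line bundle. Put
$$t_1=(1+s)(\mu(w)-\mu(v)),\qquad\mathfrak Y=p^{-1}(\mathfrak M^{ss}_{v+w}).$$

**Lemma 3.6.** *For rational $0<s\ll t_0\ll1$, the following hold.*

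1. *For $t\in[t_0,t_1]$, the stack $\mathfrak E_t$ is open in $\mathfrak E$ and has a proper good moduli space. It changes at only finitely many values of $t$, all rational.*
2. *The bundle $\ell_{t_0}$ is $p$-positive on $\mathfrak Y$, and $\mathfrak E_{t_0}=\mathfrak Y^{\ell_{t_0}}$.*
3. *The stack $\mathfrak E_{t_1}$ is the total space of $\mathcal Ext(B,A)[1]$ over $\mathfrak M_v^{ss}\times\mathfrak M_w^{ss}$. This complex has amplitude $[0,1]$.*

*Proof.* (1) For a semistable arrow, the subobjects $0\to E'$ give $\mu_{\max}(E)\leq\mu_t$. This bound is uniform in $s\le1$ and $t$. So the image of the arrow has degree bounded above, and its kernel $N$ has degree bounded below. The subobject $N\to0$ has slope $\mu(N)+t/s$. Hence $N=0$ for small $s$. The bound on $\mu_{\max}(E)$ also confines all the $\mathfrak E_t$ to one finite type open substack of $\mathfrak E$.

On that substack, a subarrow $A'\to E'$ has $d(A')$ and $d(E')$ bounded above. If $\theta_t\geq0$ on it, both are also bounded below. So only finitely many classes can destabilise. This gives finiteness of the walls. It also gives openness, by Lemma 1.2(2).

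We may now take $t$ rational. The category of arrows is noetherian, so [AHH, Theorem 7.27] gives a separated good moduli space. Properness follows from Langton's algorithm [HuL, §2.B]. The maximal destabilising subobjects of the successive special fibres have non-increasing slopes in a discrete set bounded below. If the algorithm did not stop, these subobjects would stabilise and lift to every infinitesimal neighbourhood. By algebraicity of Quot, they would then destabilise the generic fibre.

(2) The slope $\mu_{t_0}$ is slightly larger than $\mu(E)$. By integrality, $\mu_{\max}(E)\le\mu_{t_0}$ forces $E$ to be semistable. For semistable $E$, a subarrow with $\mu(E')<\mu(E)$ has
$$\theta_{t_0}\leq-1/r(E)+t_0\,r(A)<0.$$
So semistability is tested on the subarrows $A\cap E'\to E'$ with $\mu(E')=\mu(E)$. These are the steps of the filtrations in $\mathfrak Y$.

For positivity, take a grading $E=\bigoplus E_i$. The degree of $\ell_{t_0}$ on the orbit closure of $A$ is a positive multiple of the difference of its weights at the two limits. That difference is
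$$\sum_i\theta_{t_0}(N_i\to0),\qquad N_i=A/\big((A\cap E_{\geq i})\oplus(A\cap E_{<i})\big).$$
Some $N_i$ is non-zero if the orbit is not a point. A non-zero quotient $N$ of $A$ has $d(N)$ bounded below, and $d(N)>0$ if $r(N)=0$. Hence $\theta_{t_0}(N\to0)=t_0r(N)+s(d(N)-\mu_{t_0}r(N))$ is positive.

(3) At $t_1$, the subobject $A\to A$ and the quotient $0\to B$ have equal slopes. So the arrow is semistable exactly when both are, that is, when $A$ and $B$ are semistable. In that case $\mathrm{Hom}(B,A)=0$. ∎

*Proof of Theorem 3.5 for non-proportional classes.* The additive class $c_1\mathcal Ext(W,-)$ acts as a derivation for both brackets. It therefore suffices to compare them on $z^k\,a\boxtimes b$, with $a\in\mathfrak g^\sigma_v$ and $b\in\mathfrak g^\sigma_w$.

The product in the reverse order is supported on unstable objects. So by (3.1), we must show that for $g\in R_{v+w}$,
$$\int_{\overline{\mathfrak M}{}^{ss}_{v+w}}g\cap p_*q^!(z^ka\boxtimes b)=\mathrm{Res}_z\,z^k\int_{\overline{\mathfrak M}{}^{ss}_v\times\overline{\mathfrak M}{}^{ss}_w}g(A\oplus B)\,e(\mathcal Ext(B,A))\cap(a\boxtimes b).\tag{3.4}$$

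Let $\mathfrak E^\circ$ be the union of $\mathfrak Y$, the $\mathfrak E_t$ for $t_0\le t<t_1$, and the non-split part of $\mathfrak E_{t_1}$. It contains no split sequence. So for a large interval $I$, the quasi-smooth map
$$\overline{\mathfrak E}{}^\circ\to\overline{\mathfrak M}_v(I)\times\overline{\mathfrak M}_w(I)$$
has unipotent relative stabilisers. Lift $a$ and $b$ by Lemma 2.3, pull back, and cap with $z^kg$. This gives one class $c\in H^\blacktriangle(\overline{\mathfrak E}{}^\circ)$.

By Lemma 3.2, Lemma 3.6(2) and (2.1), the left side of (3.4) is the integral of $c$ over $\overline{\mathfrak E}_{t_0}$. For $t'$ near $t$ we have $\mathfrak E_{t'}=(\mathfrak E_t)^{\ell_{t'}}$. So (2.1), applied to the identity map, shows that the integral over $\overline{\mathfrak E}_t$ is constant on $[t_0,t_1)$.

For $t$ just below $t_1$, the stack $\overline{\mathfrak E}_t$ is the semistable locus of $\mathbb P(\mathcal Ext(B,A)[1])$ for the relatively ample bundle $\ell_t$. By (2.1) and Lemma 2.4, the integral is the right side of (3.4). ∎

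## 4. Opposite phases

This section proves the following result.

**Theorem 4.1.** *Let $\sigma$ be generic, and let $v,w$ be classes of non-zero objects of $\mathcal P(\phi)$. Then $\iota$ is injective on $\hat{\mathfrak g}_v^\sigma$. The bracket $[\hat{\mathfrak g}_v,\hat{\mathfrak g}_{-w}]$ lies in $\hat{\mathfrak g}_{v-w}$ if $v\neq w$, and in $\hat{\mathfrak h}$ if $v=w$.*

By Lemma 3.1, injectivity need only be checked on $\mathfrak g_v^\sigma$.

### 4.1. The Cartan subalgebra

Define a functional on $\mathfrak g_v^\sigma\otimes\mathfrak g_v^\sigma[z]$ by
$$\kappa(c)=\mathrm{Res}_z\int e(\mathcal Ext(B,A))^{-1}\cap c .$$
Let $J$ be the ideal of the diagonal. It is generated by $z$ and the elements $g\otimes1-1\otimes g$, for $g\in R_v$.

**Lemma 4.2.** *If $\kappa$ vanishes on multiples of $J^2$, then $[\hat{\mathfrak g}_v,\hat{\mathfrak g}_{-v}]\subset\hat{\mathfrak h}$.*

*Proof.* The bracket is spanned by non-negative modes of the classes $y=\bar a_{(k)}\overline{b^-}\in V_0$. Let $\mathfrak m$ be the ideal of classes vanishing at the zero object. For $g\in\mathfrak m$, the class $g(A\oplus B[1])$ vanishes on the diagonal. So $y$ annihilates $\mathfrak m^2$.

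The positive-degree Chern classes of $\mathcal Ext$ on $\mathfrak M_0\times\mathfrak M$ have their first components in $\mathfrak m$. The formula for $Y$ then shows that, for $l\geq0$, the mode $y_{(l)}$ is cap product with $c_{l+1}(\mathcal Ext)/y=\pm l!\,\mathrm{ch}_{l+1}(\mathcal Ext)/y$. ∎

### 4.2. Spherical and isotropic phases

In the spherical case, the only torsion classes are multiples of the point class of the stable object. Here $e(\mathcal Ext)^{-1}=z^{-2}$, and Theorem 4.1 follows from Lemma 4.2.

In the isotropic case, $\mathfrak g^\sigma_\delta=H_*(S)$. The complex $\mathcal Ext$ is a line bundle on the diagonal $\Delta_S$, placed in degree $2$. Since $c_1(S)=0$,
$$e(\mathcal Ext)^{-1}=1+[\Delta_S]/z^2.\tag{4.1}$$
Lemma 4.2 gives $[\hat{\mathfrak g}_\delta,\hat{\mathfrak g}_{-\delta}]\subset\hat{\mathfrak h}$.

For $\gamma\in H_*(S)$, put $x_1(\gamma)=\bar\gamma$ and $x_{n+1}(\gamma)=\overline{[S]}_{(1)}x_n(\gamma)$. By (4.1), the class $x_n(\gamma)$ comes from the small diagonal of $S^n$, and depends $H^*(S)$-linearly on $\gamma$ there. Also $x_n(\mathrm{pt})$ is $\pm(n-1)!$ times a point class.

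For $\beta\in H^*(S)$, a slant product of $\mathrm{ch}_2\mathcal Ext$ gives a class $f_\beta\in R_{n\delta}$ restricting to $\sum_i\mathrm{pr}_i^*\beta$. Hence
$$f_\beta\cap x_n(\gamma)=n\,x_n(\beta\cap\gamma).\tag{4.2}$$
By Poincaré duality, $\gamma\mapsto x_n(\gamma)_{(0)}$ is injective.

By (3.1) and Theorem 3.5, these operators lie in the subalgebra generated by $\hat{\mathfrak g}_\delta$, and in $\hat{\mathfrak g}_{n\delta}$. They have order zero, so they lie in $\iota(\mathfrak g^\sigma_{n\delta})$. But $\dim\mathfrak g_{n\delta}^\sigma=\dim H^*(S)$. Thus $\iota$ is injective, and $\hat{\mathfrak g}_\delta$ generates every $\hat{\mathfrak g}_{n\delta}$. The same holds for $-\delta$. The remaining brackets follow from the Jacobi identity.

### 4.3. Hyperbolic phases

Using the shift if necessary, assume $w\leq v$. Let $F$ be a framing of $v$, and let $A\to K\to F$ be the family over $Q(F,v)$. Then $Q^-(K,w)$ parametrises the further choice of a subobject $B\subset A$. Passing to $A/B$ maps it properly to $Q(F,v-w)$. Pullback and pushforward define
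$$\Psi\colon\hat{\mathfrak g}_v^\sigma\otimes\hat{\mathfrak g}_w^\sigma\to H_*(Q(F,v-w)).$$
This map is $H^*(\mathfrak M_{v-w})$-linear, where $g$ acts on the source by $g(A\oplus B[1])$. The space $Q^-(F,w)$ is empty. So by Lemma 3.4,
$$\Psi(a\otimes b)\ \text{ maps to }\ \pm[\iota a,\iota b^-]\,[F]\ \text{ in }V.\tag{4.3}$$

**Step 1: the bracket for $w<v$.** Let $\mathcal V=\mathrm{Ext}^1(F,-)$, of ranks $n>m$ in classes $v,w$. Define $\Psi$ using the framing $F^{\oplus k}$.

The map $\Psi$ kills all multiples of $c_i(\mathcal V_A-\mathcal V_B)$ for $i>n-m$. Its source is a finite module over $\mathbb C[u_A,u_B]$. Modulo nilpotent operators, the total Chern class acts by $(1+\tau u_A)^n/(1+\tau u_B)^m$. This is a polynomial in $\tau$ of degree at most $n-m$ only if $u_A=u_B$. Moreover $\xi_2(A\oplus B[1])$ is a multiple of $z^2$ modulo nilpotent operators. So a power $\xi_2^N$, with $N$ independent of $k$, kills the image of $\Psi$.

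The space $Q(F^{\oplus k},v-w)$ is open in a vector bundle over $\mathfrak M^{ss}_{v-w}$. The codimension of its complement tends to infinity with $k$. So pullback from $H^{BM}(\mathfrak M^{ss}_{v-w})$ is bijective in any fixed range of degrees, for $k$ large.

For homogeneous $a,b$, the class $\Psi(a\otimes b)$ is therefore the pullback of a class $c$ whose degree is independent of $k$, and $\xi_2^Nc=0$. By Proposition 1.5, $c\in\hat{\mathfrak g}^\sigma_{v-w}$. By (4.3), the operator $[\iota a,\iota b^-]\mp\iota c$ kills $[F^{\oplus k}]$. Its order is bounded independently of $k$, so it vanishes by Lemma 3.1.

**Step 2: injectivity.** Take $w=v$, and take $F$ stable of large class $f$. Then $\Psi$ restricts to a bilinear form on $\mathfrak g_v^\sigma$. We show that this form is non-degenerate. Injectivity then follows from (4.3).

Let $M^\circ\subset M_{v+f}$ be the open set of objects having a Jordan–Hölder factor of class at least $f$. Let $\mathcal N$ parametrise those objects over $M^\circ$ that have no non-zero quotient in $\mathcal P(\phi)$ of class at most $v$. The large factor is the top of such an object and occurs once, so all endomorphisms are scalar.

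In the local model of Theorem 1.3(1), the large factor is a vertex of dimension one. The space $\mathcal N$ consists of the modules generated at that vertex. So $\nu\colon\mathcal N\to M^\circ$ is étale locally the product of an affine space with the projective semismall map from a Nakajima quiver variety. Thus $\mathcal N$ is smooth, and $\mathcal S=\nu_*\mathbb C[\dim\mathcal N]$ is a pure Hodge module polarised by the intersection form [Sa, dCM].

Let $P$ be the component of the stable locus of $M_f$ containing $F$. Direct sum identifies $P\times M_v$ with a closed subset of $M^\circ$; write $i$ for the inclusion. Its preimage $\widetilde Q\subset\mathcal N$ is the family of the spaces $Q(F',v)$ for $F'\in P$. Smooth pullback gives a map
$$\mathbb C_P[\dim P]\boxtimes\mathcal H_v\to i^!\mathcal S .$$
For $f$ large, the codimension estimate of Step 1 makes it an isomorphism on ${}^pH^0$. So $\mathbb C_P[\dim P]\boxtimes\mathcal{BPS}_v$ is a Hodge submodule of $\mathcal S$.

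A polarisation is non-degenerate on every Hodge submodule. Apply Verdier duality to the point class and the fundamental class of $P$, and use Proposition 1.5(4). We obtain a perfect pairing on $\mathfrak g^\sigma_v$. It sends $(a,b)$ to the intersection number in $\mathcal N$ of the pullbacks of $a$ to $Q=Q(F,v)$ and of $b$ to $\widetilde Q$.

It remains to identify this pairing with $\Psi$. Both are degrees of Gysin pullbacks from $Q\times\overline{\mathfrak M}{}^{ss}_v$. The first pulls back to the derived fibre product $Q\times_{\mathcal N}\widetilde Q$, and the second to $Q^-(K,v)$. The natural map from the former to the latter is an isomorphism on classical truncations, both of which are $Q$.

On tangent complexes relative to $Q\times\mathfrak M_v^{ss}$, this map is
$$\mathrm{fib}\big(\tau_{\leq0}(\mathcal Ext(F,K)[1])\to\tau_{\leq0}(\mathcal Ext(K,K)[1])\big)\to\mathcal Ext(B,K).$$
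It is an equivalence, because $\mathrm{Ext}^2(F,K)\to\mathrm{Ext}^2(K,K)$ is dual to the isomorphism $\mathrm{Hom}(K,K)\to\mathrm{Hom}(K,F)$. So the two pairings agree.

**Step 3: the bracket for $w=v$.** Let $J'$ be the ideal of classes $h$ such that $\kappa$ vanishes on multiples of $hJ$. By Lemma 4.2, it suffices to prove $J\subset J'$.

Let $K$ be a family of framings over a proper space $T$, and let $x\in H_*(T)$. The construction of $\Psi$ and formula (4.3) apply with $[K,x]$ in place of $[F]$. On the correspondence we have $B=A$. So the commutator applied to $[K,x]$ vanishes on multiples of $J$.

On the other hand, by (3.2), the two terms of the commutator are the expansions of one rational function for $|u_A|>|u_B|$ and for $|u_B|>|u_A|$. Their difference is the residue at $z=0$. Hence, with $u=u_B$,
$$\big\langle[\iota a,\iota b^-][K,x],1\big\rangle=\pm\mathrm{Res}_u\ \kappa\Big(\Big\langle x,\frac{e(\mathcal Ext(K,A))}{e(\mathcal Ext(K,B))}\Big\rangle\cap(a\boxtimes b)\Big).$$
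We may multiply $a\boxtimes b$ by any power of $u$. So the ratio of Euler classes is $1$ modulo $H^*(T)\otimes J'$. Taking logarithms, and setting $u_B=0$, we obtain
$$\mathrm{ch}\,\mathcal Ext(K,A)\equiv\mathrm{ch}\,\mathcal Ext(K,B)\pmod{H^*(T)\otimes J'}.\tag{4.4}$$
Use $W=F[-1]$ to define $u$. Then the case $K=F$ gives $z\in J'$.

The congruence (4.4) also holds for any family $G$ of objects of $\mathcal P(\phi)$ of class $v$. To see this, choose non-isomorphic stable framings $F,F'$ and form the universal extensions
$$0\to F\otimes\mathrm{Ext}^1(G,F)^\vee\to G'\to G\to0,\qquad0\to G'\to K\to F'\otimes\mathrm{Ext}^1(F',G')\to0 .$$
The functors $\mathrm{Ext}^1(-,F)$ and $\mathrm{Ext}^1(F',-)$ are exact and faithful on the objects involved. So $K$ has no subobject or quotient of non-zero class at most $v$, and is a family of framings. The outer terms involving $F$ and $F'$ are families of framings too. Additivity of (4.4) gives the claim.

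Let $R'\subset R_v$ be generated by the Künneth components of $\mathrm{ch}\,\mathcal Ext(K,-)|_{u=0}$ for all these families. We have shown that $g\otimes1-1\otimes g\in J'$ for $g\in R'$.

By Lemma 3.4, each functional $\Psi(a,-)$ has the form $b\mapsto\int g'\cap b$ with $g'\in R'$. By Step 2, every functional on $\mathfrak g_v^\sigma$ has this form. Given $g\in R_v$, choose $g'\in R'$ with $\int(g-g')\cap b=0$ for all $b$. Replacing $b$ by its $R_v$-multiples shows that $\iota((g-g')\cap b)=0$. By injectivity, $g$ and $g'$ act equally on $\mathfrak g_v^\sigma$. Hence $J\subset J'$. This completes the proof of Theorem 4.1. ∎

## 5. The double

**Theorem 5.1.** *The subspace $\hat{\mathfrak g}=\hat{\mathfrak h}\oplus\bigoplus_{v\neq0}\hat{\mathfrak g}_v$ of $\mathrm{End}(V)$ is a Lie superalgebra with the properties stated in Theorem A.*

*Proof.* The subspace is independent of $\sigma$ by Proposition 3.3. The abelian algebra $\hat{\mathfrak h}$ normalises each $\hat{\mathfrak g}_v$.

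Take non-zero classes $v,w$ and a generic $\sigma$. If they lie on opposite rays, Theorem 4.1 places their bracket in $\hat{\mathfrak g}$. Otherwise a rotation of $\sigma$ puts both phases in $(0,1]$, and Theorem 3.5 applies. So $\hat{\mathfrak g}$ is a Lie superalgebra.

For any $\sigma$, the map $\iota\colon\mathfrak p_\sigma\to\hat{\mathfrak n}_\sigma$ is a homomorphism by Theorem 3.5. It is bijective by Theorem 4.1 and Proposition 3.3. Proposition 1.5 now gives (1). Property (2) holds because $\hat{\mathfrak g}_v=0$ whenever $v\ne0$ and $Z(v)=0$.

An equivalence identifies the stacks $\mathfrak M$, the complexes $\mathcal Ext$, the semistable loci, the torsion classes and their integrals. It thus identifies the Lie superalgebras, for corresponding choices of $\varepsilon$. Two choices differ by a symmetric bicharacter. This has the form $\lambda(v)\lambda(w)/\lambda(v+w)$ for some $\lambda\colon\Lambda\to\mathbb C^\times$, and rescaling by $\lambda$ removes the difference. This proves (3). ∎

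**Corollary 5.2.** *Put $\hat{\mathfrak n}^\circ_\sigma=\bigoplus_{\mathrm{Im}Z(v)>0}\hat{\mathfrak g}_v$. The algebras $\mathsf U(\hat{\mathfrak n}^\circ_\sigma)$ are the stalks of a sheaf $\mathcal U$ with the properties stated in Theorem B.*

*Proof.* An element of $\mathsf U(\hat{\mathfrak n}_\sigma^\circ)$ involves finitely many classes $v$, and the condition $\mathrm{Im}Z(v)>0$ is open. So these algebras form a subsheaf of the constant sheaf.

The Lie superalgebra $\hat{\mathfrak n}_\sigma$ is the semidirect product of the ideal $\hat{\mathfrak n}_\sigma^\circ$ with its part of phase $1$. The enveloping algebra of that part is the COHA of $\mathcal P(1)$. Theorem 5.1 gives the smash product description.

Finally, suppose a germ at $\sigma$ lies in $\mathsf U(\hat{\mathfrak n}_{\sigma'})$ for all nearby $\sigma'$. Take for $\sigma'$ the rotation with heart $\mathcal P(-\eta,1-\eta]$. By PBW the germ lies in $\mathsf U(\hat{\mathfrak n}_\sigma\cap\hat{\mathfrak n}_{\sigma'})\subset\mathcal U_\sigma$. ∎

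**Corollary 5.3.** *For $v\neq0$, the space $\hat{\mathfrak g}_v$ is a cyclic module over $\mathsf U(\hat{\mathfrak h})$.*

*Proof.* Take $\sigma$ generic. The spherical case is clear, and the isotropic case follows from (4.2). In the hyperbolic case, Step 3 shows that the dual of $\mathfrak g^\sigma_v$ is a cyclic $R'$-module. The form $\Psi$ is non-degenerate and kills $J$, so it identifies this module with $\mathfrak g_v^\sigma$. Both $u$ and the elements of $R'$ are polynomials in $\hat{\mathfrak h}$. ∎
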